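\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pom}{\partial\Omega}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniform rectifiability and non-divergence equations]
{Uniform rectifiability and non-divergence equations: the F. and M. Riesz theorem holds exactly in the quasilinear case}
\author{Claude}
\date{Autonomous unpublished manuscript}

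\begin{abstract}
We determine which uniformly elliptic equations $F(D^2u,\nabla u)=0$, homogeneous and Lipschitz in the direction of the gradient, obey the theorems of F. and M. Riesz and of Dahlberg. If the equation is quasilinear, with or without divergence structure, then in a 1-sided NTA domain with uniformly rectifiable boundary, positive solutions vanishing on the boundary have a normal derivative whose logarithm is in $BMO$. For every other equation there is a $C^1$ domain in which this derivative is zero almost everywhere, or infinite almost everywhere. The converse theorem requires only ellipticity. If a solution of any uniformly elliptic non-divergence equation, even one with merely measurable coefficients, grows linearly from big pieces of the Ahlfors-David regular boundary of a 1-sided NTA domain, then that boundary is uniformly rectifiable. In divergence form the last statement is known to be false.
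\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorem of F. and M. Riesz \cite{RR} says that harmonic measure and arclength on a rectifiable Jordan curve have the same null sets. In terms of the Green function, it gives a normal derivative which is finite and non-zero at almost every boundary point. Dahlberg \cite{Da} proved a scale invariant version for Lipschitz domains in $\ree$, and David and Jerison \cite{DJ} and Semmes \cite{Se} treated chord-arc domains. Hofmann and Martell \cite{HM} and, for the converse, Hofmann, Martell and Uriarte-Tuero \cite{HMU} then identified the exact geometric hypothesis: in a 1-sided NTA domain with Ahlfors-David regular boundary, the scale invariant theorem holds if and only if the boundary is uniformly rectifiable.

When it is phrased in terms of normal derivatives, the theorem does not mention harmonic measure, and it makes sense for any elliptic equation. Its proofs, however, use that the normal derivative is the density of a measure, produced by the divergence structure of the equation. In this paper we find out what remains of each half of the equivalence when that structure is absent. Our results may be summarized as follows; the terms are defined in Subsection \ref{ss.def}.

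\begin{theorem}\label{th.summary}
Let $\Omega\subset\ree$, $n\ge1$, be a 1-sided NTA domain with Ahlfors-David regular boundary, and let $F$ be admissible and quasilinear. The following are equivalent:
\begin{enumerate}
\item $\pom$ is uniformly rectifiable.
\item The solutions of $F(D^2u,\nabla u)=0$ have linear growth on big pieces of $\pom$.
\item For some ellipticity constant, the Pucci class $\cS$ has linear growth on big pieces of $\pom$.
\end{enumerate}
If instead $F$ is admissible and not quasilinear, there is a $C^1$ graph domain in which, at almost every boundary point, no positive solution vanishing on the boundary near that point is comparable to the distance to the boundary.
\end{theorem}

Let us compare this with earlier work. The domains of \cite{HM} were shown in \cite{AHMNT} to be chord-arc. For the Laplacian, the Harnack Chain condition was later replaced by the optimal connectivity hypothesis \cite{AHMMT}. The equivalence of \cite{HM,HMU} holds for divergence form operators whose coefficients satisfy a Carleson measure condition \cite{KP,HMMTZ}, and versions in terms of the Green function appear in \cite{DM2,FLM}. Some hypothesis on the coefficients is needed in both directions. For the direct theorem this goes back to \cite{CFK}. For the converse, David and Mayboroda \cite{DM1} constructed a uniformly elliptic operator $\operatorname{div}(a\nabla)$, on the complement of the four corners Cantor set, whose Green function is comparable to the distance to that set. The implication $(3)\Rightarrow(1)$ shows that no such example exists in non-divergence form, however rough the coefficients.

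For the $p$-Laplacian, the direct theorem is due to Lewis and Nystr\"om \cite{LN}, and the converse, with no connectivity assumption, to Hofmann, Le, Martell and Nystr\"om \cite{HLMN}. Both use the Riesz measure of the solution. For non-divergence and fully nonlinear equations, the results known to us are pointwise. A Dini condition at a boundary point gives linear growth there, and without it linear growth may fail at that point; see \cite{AN,TL}. We are not aware of an earlier almost everywhere result, positive or negative, for nonlinear equations without divergence structure on rough boundaries.

We mention two limits of our results. We keep the Harnack Chain condition, so we do not recover \cite{AHMMT} or \cite{HLMN} in the variational case. Also, we prove that the logarithm of the normal derivative is in $BMO$, and we make no claim that the derivative itself satisfies a reverse H\"older inequality.

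\subsection{Notation and definitions}\label{ss.def}

Points of $\ree$ are written $X=(y,t)$ with $y\in\R^n$. We put $B_r=B(0,r)$ and $B_r^+=B_r\cap\{t>0\}$, and $B'(y,r)$ is a ball in $\R^n$. For a domain $\Omega$ we set $\delta(X)=\dist(X,\pom)$, $\sigma=H^n|_{\pom}$ and $\Delta(x,r)=B(x,r)\cap\pom$. Constants $c,C$, and those implicit in $\lesssim$ and $\approx$, depend only on $n$ and on the constants in the hypotheses, unless we say otherwise.

\begin{definition}[\textbf{Domains}]
The boundary $\pom$ is \emph{Ahlfors-David regular} (ADR) if $\sigma(\Delta(x,r))\approx r^n$ for $x\in\pom$ and $0<r<\diam\pom$. It is \emph{uniformly rectifiable} (UR) if, in addition, a fixed fraction of each such $\Delta(x,r)$ is covered by the image of $B'(0,r)$ under a map with a fixed Lipschitz constant.

The \emph{Corkscrew condition} asks that each such $B(x,r)\cap\Omega$ contain a ball of radius $c_*r$. The \emph{Harnack Chain condition} asks that any $X,Y\in\Omega$ with $|X-Y|\le A\min(\delta(X),\delta(Y))$ be joined by a chain of at most $C(A)$ overlapping balls in $\Omega$, each with radius comparable to its distance to $\pom$. A domain with both properties is \emph{1-sided NTA}. It is \emph{NTA} if $\ree\setminus\overline\Omega$ also satisfies the Corkscrew condition, and \emph{chord-arc} if moreover $\pom$ is ADR.
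\end{definition}

Chord-arc domains have UR boundaries \cite{DJ,Se}, and a 1-sided NTA domain with UR boundary is chord-arc \cite{AHMNT}. We use the dyadic cubes $Q$ of an ADR set \cite{DS}. Each has a side length $\ell(Q)\in2^{\Z}$ and a center $x_Q$, with $\Delta(x_Q,c\ell(Q))\subset Q\subset\Delta(x_Q,C\ell(Q))$.

\begin{definition}[\textbf{The Pucci class}]
Fix $\Lambda\ge1$. For a symmetric matrix $M$, let $\cP^+(M)$ and $\cP^-(M)$ be the supremum and infimum of $\tr(AM)$ over $\Lambda^{-1}I\le A\le\Lambda I$. Then $\cS(D)$ is the set of continuous functions on the open set $D$ with $\cP^-(D^2u)\le0\le\cP^+(D^2u)$ in the viscosity sense.
\end{definition}

This class contains the $W^{2,n+1}_{\rm loc}$ solutions of every equation $\tr(A(X)D^2u)=0$ with $A$ measurable and $\Lambda^{-1}I\le A\le\Lambda I$. It is preserved by similarities, by multiplication by real numbers, by addition of affine functions, and by locally uniform limits.

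\begin{definition}[\textbf{Admissible and quasilinear equations}]
A function $F(M,p)$, defined for $p\ne0$, is \emph{admissible} if
\begin{gather}
\cP^-(N)\le F(M+N,p)-F(M,p)\le\cP^+(N),\label{F1}\\
F(aM,bp)=aF(M,p)\quad\text{for }a,b>0,\label{F2}\\
|F(M,p)-F(M,p')|\le\Lambda|M|\,|p-p'|\quad\text{for }|p|=|p'|=1.\label{F3}
\end{gather}
It is \emph{quasilinear} if $\{M:F(M,p)=0\}$ is a linear subspace for every $p$.
\end{definition}

A \emph{solution} is a viscosity solution of $F(D^2u,\nabla u)=0$. Where the test function has zero gradient, $F$ is read as $\cP^+$ for subsolutions and as $\cP^-$ for supersolutions. Thus solutions belong to $\cS$. The normalized $p$-Laplacians, and the uniformly elliptic Pucci, Bellman and Isaacs operators with constant coefficients, are admissible.

Suppose $F$ is quasilinear, and define the number $T$ by $F(M-TI,p)=0$. Then $T$ is linear in $M$, has the sign of $F(M,p)$, and is comparable to it. Hence the equation is equivalent to
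\begin{equation}\label{eq.ql}
\tr\big(A(\nabla u)D^2u\big)=0,
\end{equation}
where $A$ is uniformly elliptic, homogeneous of degree $0$, and, by \eqref{F3}, Lipschitz on the unit sphere. Conversely, every such $A$ gives an admissible quasilinear $F$.

For $u>0$ and $x\in\pom$ we set
\[
k(x,s)=\frac1s\sup_{\Omega\cap B(x,s)}u,\qquad
\Gamma_r(x)=\{X\in\Omega:\ |X-x|<\min(r,2\delta(X))\}.
\]
When $u$ is the Green function of the Laplacian in a chord-arc domain, $k(x,s)$ is comparable to the mean of the Poisson kernel over $\Delta(x,s)$.

\begin{definition}[\textbf{Linear growth on big pieces}]\label{def.lg}
A class of functions has \emph{linear growth on big pieces} of $\pom$ if there is a $K$ with the following property. For every $x_0\in\pom$ and $0<r<K^{-1}\diam\pom$ there are a function $u$ of the class on $\Omega\cap B(x_0,2r)$, and a Borel set $E\subset\Delta(x_0,r)$ with $\sigma(E)\ge K^{-1}r^n$, such that
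\begin{equation}\label{eq.lg}
K^{-1}\delta\le u\le K\delta\quad\text{in }\Gamma_r(x),\quad\text{for all }x\in E.
\end{equation}
\end{definition}

\subsection{The main results}

We begin with the converse theorem, in which there is no hypothesis on the equation other than ellipticity.

\begin{theorem}\label{th.converse}
Let $\Omega$ be a 1-sided NTA domain with ADR boundary.
\begin{enumerate}
\item[(a)] If $\cS$ has linear growth on big pieces of $\pom$, then $\Omega$ is chord-arc, and so $\pom$ is UR. The constants depend only on $n$, $\Lambda$, $K$ and the ADR and 1-sided NTA constants.
\item[(b)] Let $U$ be open and $u\in\cS(\Omega\cap U)$. The set of $x\in\pom\cap U$ such that $u/\delta$ is bounded above and below by positive constants in some $\Gamma_r(x)$ is $n$-rectifiable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th.direct}
Let $\Omega$ be a 1-sided NTA domain with UR boundary, and let $F$ be admissible and quasilinear. There is a constant $C_0$ for which the following holds. Let $x_0\in\pom$ and $r<C_0^{-1}\diam\pom$, and let $u$ be a positive solution in $\Omega\cap B(x_0,C_0r)$ which vanishes continuously on $\Delta(x_0,C_0r)$. Then for all $\lambda>0$,
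\begin{equation}\label{eq.JN}
\sigma\Big\{x\in\Delta(x_0,r):\ \sup_{0<s<r}\Big|\log\frac{k(x,s)}{k(x_0,r)}\Big|>\lambda\Big\}\le C_0\,e^{-\lambda/C_0}\,r^n.
\end{equation}
Moreover, the normal derivative $k(x)=\lim_{s\to0}k(x,s)$ exists and lies in $(0,\infty)$ for $\sigma$-a.e. $x\in\Delta(x_0,r)$.
\end{theorem}

Applied to smaller balls, \eqref{eq.JN} shows that $\log k$ is locally in $BMO$, with a uniform bound.

\begin{theorem}\label{th.fail}
Let $F$ be admissible and not quasilinear. After a rotation, there is a periodic $f\in C^1(\R^n)$, with $\|\nabla f\|_\infty$ as small as we wish, such that $\Omega=\{t>f(y)\}$ has the following property. There are a value $k_*\in\{0,\infty\}$ and a $\sigma$-null set $\mathcal N$ such that
\[
\lim_{s\to0}k(x,s)=k_*
\]
for every $x\in\pom\setminus\mathcal N$, and every $u$ which, near $x$, is a positive solution in $\Omega$ vanishing continuously on $\pom$.
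\end{theorem}

Solutions as in Theorems \ref{th.direct} and \ref{th.fail} always exist; see Appendix \ref{app}.

\section{Plan of the proofs}

Theorem \ref{th.converse} is proved in Section \ref{s.cork}. Where a ball touches the boundary from inside, a non-negative function of the Pucci class with at most linear growth is asymptotically linear. If the function also dominates $\delta$, then the whole tangent plane lies close to the complement of $\Omega$. Harnack Chains cannot cross that plane, and so there is an exterior ball behind it.

For Theorem \ref{th.direct} we use a corona decomposition. In the region attached to one tree the direction of $\nabla u$ is nearly constant, although its length may vary a great deal. In Section \ref{s.carleson} we show that this alone implies a Carleson measure estimate for $\log|\nabla u|$. The reason is that the oscillation of $A(\nabla u)$ enters \eqref{eq.ql} multiplied by $D^2u$, so that it contributes only quadratic errors. The trees are put together in Section \ref{s.direct}.

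For Theorem \ref{th.fail} we add ripples of slope $\eps_j$ to a hyperplane, at widely separated scales. The $j$th ripple changes $\log k$ by about $\eps_j$ times the normal derivative of a periodic solution of $F(D^2W,e_{n+1})=0$. If that derivative has non-zero mean, then $\log k$ drifts like $\sum\eps_j$, while the slope of the boundary can be controlled by $\sum\eps_j^2$. This is carried out in Section \ref{s.fail}. The main point is the Drift Lemma \ref{l.drift}, which says that \emph{every} nonlinear equation has such a periodic solution. Its proof is deferred to Section \ref{s.drift}. There we show that, if there were no drift, certain two-dimensional sections of the zero set of $F(\cdot,e_{n+1})$ would be entire solutions of an elliptic equation, and hence planes.

\section{Basic estimates}\label{s.basic}

We shall use the following known facts. In them, $\alpha_0\in(0,1)$ depends on $n$ and $\Lambda$, and $G(M)$ is any function satisfying \eqref{F1} with $G(0)=0$.

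\begin{enumerate}
\item[(P1)] Functions in $\cS$ satisfy the maximum principle, Harnack's inequality and interior H\"older estimates. At boundary points with exterior Corkscrew balls, their modulus of continuity is controlled by their size and by that of their boundary values \cite[Ch.~3, 4]{CC}.
\item[(P2)] The difference of two solutions of $G(D^2v)=0$ is in $\cS$, and solutions satisfy interior $C^{1,\alpha_0}$ estimates \cite[Ch.~5]{CC}.
\item[(P3)] If $\cP^+(D^2v)\ge0$ and $v\le1$ in $B_R^+$, and $v\le0$ on $\{t=0\}$, then $v\le Ct/R$ in $B^+_{R/2}$. This follows from the usual barrier.
\item[(P4)] (Krylov; see \cite{SS}.) If $v\in\cS(B_1^+)$, $|v|\le1$, and $v=0$ on $\{t=0\}$, then $|v-at|\le C|X|^{1+\alpha_0}$ for some $a$ with $|a|\le C$. If $v\ge0$, then $a\gtrsim v(0,1/2)$, by Hopf's lemma.
\item[(P5)] (Silvestre and Sirakov \cite{SS}.) If in (P4) we have $G(D^2v)=0$, then $|v-P|\le C|X|^{2+\alpha_0}$ for some quadratic polynomial $P$.
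\item[(P6)] (Carleson estimate.) Let $\Omega$ be NTA, $x\in\pom$ and $Cs<\diam\pom$. If $u\in\cS(\Omega\cap B(x,Cs))$ is positive and vanishes on $\pom$, then $k(x,2s)\approx k(x,s)\approx u(X)/s$ for $X\in\Omega\cap B(x,2s)$ with $\delta(X)\gtrsim s$. The standard proof \cite{JK} uses only (P1).
\end{enumerate}

By (P1)--(P3), each bounded continuous $g$ on $\R^n$ has a unique bounded continuous extension $\mathcal W_G[g]$ to $\{t\ge0\}$ which solves $G(D^2v)=0$. Bounded sub- and supersolutions may be compared with it.

We call an open set $D$ \emph{$\beta$-flat} if $\{t>\beta\}\cap B_1\subset D\cap B_1\subset\{t>-\beta\}$.

\begin{lemma}\label{l.flat}
Let $D$ be $\beta$-flat, and let $u\in\cS(D\cap B_1)$ vanish continuously on $\partial D\cap B_1$.
\begin{enumerate}
\item[(a)] There are $\theta,\beta_0\in(0,1/2)$ such that, if $\beta\le\beta_0$ and $|u-t|\le E$ in $D\cap B_1$, then $|u-at|\le\theta(E/4+C\beta)$ in $D\cap B_\theta$, for some $a$ with $|a-1|\le C(E+\beta)$.
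\item[(b)] Given $\eps,M>0$ there are $r_1,\beta_1>0$ such that, if $\beta\le\beta_1$ and $0<u\le Mu(0,1/2)$, then $|u-at|\le\eps ar_1$ in $D\cap B_{r_1}$, for some $a>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $v=(u-t)/(E+\beta/\beta_0)$. Then $|v|\le1$, and $|v|\le\beta_0$ on $\partial D\cap B_1$. Applying (P3) to $(|v|-\beta_0)^+$, extended by zero, we get $|v|\le\beta_0+C(t+\beta)$ in $D\cap B_{1/4}$. So along any sequence of examples with $\beta_0\to0$, a subsequence of the functions $v$ approaches, uniformly on $D\cap B_{1/4}$, a function of $\cS(B_{1/4}^+)$ which vanishes for $t\le0$. Choose $\theta$ so that (P4) gives an error at most $\theta/8$ in $B_\theta^+$ for any such limit. It follows that, for $\beta_0$ small, $|v-a't|\le\theta/4$ in $D\cap B_\theta$, with $|a'|\le C$. This is (a).

For (b), apply the same compactness to $u/u(0,1/2)$. By (P4) and Harnack's inequality, each limit is $at+O(M|X|^{1+\alpha_0})$ with $a\gtrsim1$. Choose first $r_1$, and then $\beta_1$.
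\end{proof}

\begin{lemma}\label{l.interior}
Let $F$ be quasilinear, and let $u$ be a solution in $B_1$ with $|u-b-p\cdot X|\le\eps$, where $b\in\R$ and $|p|=1$. If $\eps$ is small, then $u\in C^2\cap W^{3,2}(B_{1/4})$, and $|\nabla u-p|+|D^2u|\le C\eps$ in $B_{1/4}$.
\end{lemma}

\begin{proof}
Allow $1/2\le|p|\le2$. The functions $(u-b-p\cdot X)/\eps$ are bounded and lie in $\cS$. As $\eps\to0$, their limits solve linear equations with constant coefficients. By compactness there is a $\rho\in(0,1)$ such that, for small $\eps$, $u$ is within $\rho^{3/2}\eps$ of an affine function on $B_\rho$, whose gradient differs from $p$ by $O(\eps)$. Iterating at each point, we get $\|\nabla u-p\|_{C^{1/2}(B_{1/2})}\le C\eps$. Thus $u-b-p\cdot X$ solves the linear equation \eqref{eq.ql}, with H\"older coefficients, and Schauder's estimate applies. The coefficients are then Lipschitz, so $u\in W^{3,2}_{\rm loc}$ by \cite[Theorem 9.19]{GT}.
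\end{proof}

\section{Linear growth implies exterior Corkscrew points}\label{s.cork}

The next lemma is a version for the Pucci class of Caffarelli's lemma on linear behavior at regular boundary points; cf. \cite[Ch.~11]{CS}.

\begin{lemma}\label{l.touch}
Let $|\nu|=1$ and $B=B(\nu,1)$. If $u\in\cS(B)$ and $0\le u\le K|X|$, then there is an $a\ge0$ such that $u(\rho X)/\rho\to a\,X\cdot\nu$ as $\rho\to0$, locally uniformly in $\{X\cdot\nu>0\}$.
\end{lemma}

\begin{proof}
Let $\phi(X)=(|X-\nu|^{-m}-1)/m$, with $m$ so large that $\cP^-(D^2\phi)\ge0$. Then $\phi\approx\dist(\cdot,\partial B)$ in $B\cap B_{1/2}$, and $\phi(\rho X)/\rho\to X\cdot\nu$. The quantity $a(\rho)=\inf_{B\cap B_\rho}u/\phi$ increases, as $\rho\downarrow0$, to a limit $a\le K$.

Let $U$ be the limit of $u(\rho_jX)/\rho_j$ along a sequence $\rho_j\to0$. Then $U-a\,X\cdot\nu$ is non-negative and lies in $\cS$, so it either vanishes identically or is positive. Suppose it is positive. The function $v_j=u-a(4\rho_j)\phi$ is non-negative in $B\cap B_{4\rho_j}$ and satisfies $\cP^-(D^2v_j)\le0$. For large $j$ we have $v_j\ge c\rho_j$ on $B(\rho_j\nu,\rho_j/2)$, with $c>0$ independent of $j$.

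For $z\in\partial B\cap B_{\rho_j/8}$, consider the ball of radius $\rho_j$ which is internally tangent to $B$ at $z$. It lies in $B_{4\rho_j}$, and the concentric ball of radius $\rho_j/4$ lies in $B(\rho_j\nu,\rho_j/2)$. Hopf's barrier in these balls gives $v_j\ge c'\phi$ in $B\cap B_{\rho_j/16}$. Hence $a(\rho_j/16)\ge a(4\rho_j)+c'$ for all large $j$, which contradicts the convergence of $a(\rho)$.
\end{proof}

\begin{lemma}\label{l.cork}
Given $K$, there is an $\eps>0$, depending only on $n,\Lambda,K$ and the 1-sided NTA constants of $\Omega$, with the following property. Let $x\in\pom$, $r<\diam\pom$ and $u\in\cS(\Omega\cap B(x,r))$. Suppose that $K^{-1}\delta\le u\le K\delta$ at the points of $\Omega\cap B(x,r)$ where $\delta>\eps r$. Then $B(x,r)\setminus\overline\Omega$ contains a ball of radius $\eps r$.
\end{lemma}

\begin{proof}
If not, there are counterexamples $\Omega_j,u_j$ with $\eps=1/j$, $x=0$ and $r=1$. Passing to a subsequence, $d_j=\dist(\cdot,\ree\setminus\Omega_j)$ converges locally uniformly to a function $d$, which is the distance to its own zero set. Also $u_j\to u$ locally uniformly in $O=\{d>0\}\cap B_1$, where $u\in\cS(O)$ and $K^{-1}d\le u\le Kd$.

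By the Corkscrew condition there is a $Z$ with $0<d(Z)\le|Z|\le1/4$. Choose $z\in\partial B(Z,d(Z))$ with $d(z)=0$, let $\nu$ be the inner normal to this ball at $z$, and put $d^\rho(X)=d(z+\rho X)/\rho$. These functions are 1-Lipschitz, and $d^\rho(\nu)=1$ for small $\rho$. Since $u\le K|X-z|$, Lemma \ref{l.touch} applies in $B(Z,d(Z))$. As $d\le Ku$, it gives $\limsup_{\rho\to0}d^\rho(X)\le Ka\,X\cdot\nu$ when $X\cdot\nu>0$. Therefore
\begin{equation}\label{eq.wall}
d^\rho\to0\quad\text{locally uniformly on the hyperplane }\nu^\perp.
\end{equation}

We claim that $d^\rho\to0$ uniformly on $B(-\nu,1/2)$. Otherwise there are $c_1>0$, arbitrarily small $\rho$, and points $Y_\rho$ in that ball with $d^\rho(Y_\rho)\ge c_1$. For large $j$, join $z+\rho Y_\rho$ to $z+\rho\nu$ by a Harnack Chain in $\Omega_j$. The chain meets $z+\nu^\perp$ at a point of $B(z,C\rho)$ where $d_j\ge\rho/C$, with $C$ independent of $j$ and $\rho$. Letting $j\to\infty$, we contradict \eqref{eq.wall}.

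Now fix $\rho$ so small that $d_j<c_*\rho/4$ on $B(z-\rho\nu,\rho/2)$ for all large $j$. By the Corkscrew condition, $\partial\Omega_j$ does not meet $B(z-\rho\nu,\rho/4)$. This ball is not contained in $\Omega_j$, because $d_j<\rho/4$ at its center. So it lies in $B_1\setminus\overline{\Omega_j}$, which is a contradiction for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.converse}]
Let $u$ and $E$ satisfy \eqref{eq.lg}, and take $\eps$ from Lemma \ref{l.cork}. Suppose that $z\in\pom$, $2\rho\le r$, $u$ is defined in $\Omega\cap B(z,\rho)$, and
\begin{equation}\label{eq.dense}
\dist(x,E)<\eps\rho\quad\text{for all }x\in\Delta(z,2\rho).
\end{equation}
Then every $X\in\Omega\cap B(z,\rho)$ with $\delta(X)>\eps\rho$ lies in $\Gamma_r(x)$ for some $x\in E$. By Lemma \ref{l.cork}, $B(z,\rho)$ contains an exterior ball of radius $\eps\rho$.

For (a), pick a dyadic cube $Q_0$ with $\ell(Q_0)\approx r$, $\diam Q_0\le r/4$ and $\sigma(E\cap Q_0)\gtrsim\sigma(Q_0)$. Let $m$ and $N$ be positive integers. Suppose that every subcube of $Q_0$ in the first $Nm$ generations has a descendant, $m$ generations down, which misses $E$. Then $\sigma(E\cap Q_0)\le(1-c2^{-mn})^N\sigma(Q_0)$, and this is false for a suitable $N=N(m)$. Hence there is a $Q\subset Q_0$, with $\ell(Q)\ge2^{-Nm}\ell(Q_0)$, all of whose $m$th descendants meet $E$. For $m$ large, \eqref{eq.dense} holds with $z=x_Q$ and $\rho\approx\ell(Q)\approx r$. So $B(x_0,2r)$ contains an exterior ball of radius $cr$, and $\Omega$ is chord-arc.

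For (b), the set in question is the union of the sets $E_j$ of points $x$ for which $B(x,1/j)\subset U$ and \eqref{eq.lg} holds with $K=j$ and $r=1/j$. These sets are closed. If $z$ is a $\sigma$-density point of $E_j$, then \eqref{eq.dense} holds for all small $\rho$. Thus both $\Omega$ and its complement have positive lower density at $z$, so $z$ lies in the measure theoretic boundary of $\Omega$. Since $\sigma$ is locally finite, $\Omega$ has locally finite perimeter, and its measure theoretic boundary is rectifiable \cite[Ch.~5]{EG}.
\end{proof}

\section{A Carleson measure estimate for the gradient}\label{s.carleson}

Let $g:\R^n\to\R$ be 2-Lipschitz. Fix a radial $\varphi\in C_c^\infty(B'(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$, and let $P_s$ be convolution with $\varphi_s=s^{-n}\varphi(\cdot/s)$. We use the Dahlberg-Kenig-Stein map
\[
\Phi(y,s)=\big(y,\ C_1s+P_sg(y)\big).
\]
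For a suitable $C_1=C_1(n)$, it is a smooth bi-Lipschitz map of $\{s>0\}$ onto $\{t>g(y)\}$, with $t-g(y)\approx s$. The function $\gamma=|D^2\Phi|$ satisfies $s\gamma\lesssim1$, and $s\gamma^2\,dy\,ds$ is a Carleson measure; see \cite{KP}. We write $T(y,r)=B'(y,r)\times(0,r)$.

\begin{lemma}\label{l.main}
There is an $\eta_0>0$ for which the following holds. Let $u\in C^2\cap W^{3,2}_{\rm loc}$ solve \eqref{eq.ql} in $\Phi(T(0,10))$, and suppose that
\begin{equation}\label{eq.cone}
u_t>0,\qquad|\nabla_yu|\le\eta_0u_t,\qquad(t-g(y))|D^2u|\le u_t.
\end{equation}
Define $V=(q,w)=(\nabla_yu/u_t,\ \log u_t)\circ\Phi$. Then:
\begin{enumerate}
\item[(a)] $s|\nabla V|^2\,1_{T(0,5)}\,dy\,ds$ is a Carleson measure of norm at most $C$.
\item[(b)] $\displaystyle\int_{B'(0,1)}\sup_{0<s<1}|V(y,s)-V(0,2)|^2\,dy\le C$.
\item[(c)] The limit $\lim_{s\to0}V(y,s)$ exists and is finite for almost every $y\in B'(0,1)$ at which
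\begin{equation}\label{eq.vanish}
\omega(y,r):=\sup_{B'(y,2r)\times[r,2r]}s|\nabla V|\to0\quad\text{as }r\to0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: the equations for $V$.} Put $M=D^2u/u_t$ and $q_k=u_k/u_t$ for $k\le n$. In the original variables,
\[
\partial_jq_k=M_{kj}-q_kM_{n+1,j},\qquad 1\le j\le n+1.
\]
So all entries of $M$ except the last diagonal one are bounded by $|\nabla q|+\eta_0|M|$, and \eqref{eq.ql} bounds that one by the others. For $\eta_0$ small, it follows that
\[
|\nabla V|\approx|M|\approx|\nabla q|\lesssim1/s.
\]
The matrix $A=A(\nabla u)$ is a Lipschitz function of $q$. Differentiating \eqref{eq.ql}, we get $|\tr(AD^2u_j)|\lesssim u_t|M|^2$ for each $j$, and hence $|\tr(AD^2q_k)|\lesssim|\nabla q|^2$. We pass to the variables $(y,s)$ and normalize. With $\Xi=|\nabla V|+\gamma$, this gives
\begin{equation}\label{eq.q}
|b_{ij}\partial_{ij}q|\lesssim\Xi\,|\nabla q|,\qquad|\nabla b_{ij}|\lesssim\Xi,\qquad b_{ss}=1,
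\end{equation}
where $(b_{ij})$ is symmetric and uniformly elliptic.

Next, $\nabla u\circ\Phi=e^w(q,1)$, so that
\[
M\,\partial_i\Phi=(\partial_iq,0)+(q,1)\,\partial_iw,\qquad i=1,\dots,n,s.
\]
In the basis $\{\partial_i\Phi\}$, the identities with $i\le n$ determine all entries of the symmetric form $M$ except the $(s,s)$ entry. That entry is determined by \eqref{eq.ql}. The identity with $i=s$ then gives
\begin{equation}\label{eq.system}
\partial_sV=\sum_{i=1}^nE_i\,\partial_iV,\qquad|E_i|\lesssim1,\qquad|\nabla E_i|\lesssim\Xi,
\end{equation}
because the matrices $E_i$ are smooth functions of $(A,q,D\Phi)$, which ranges over a compact set.

\smallskip
\textbf{Step 2: proof of (a).} We integrate by parts in the manner of \cite{KP}. By \eqref{eq.q}, if $\eta_0$ is small then
\[
c|\nabla q|^2\le b_{ij}\partial_{ij}|q|^2+C\gamma^2.
\]
Let $|y_0|\le6$ and $0<\eps<r\le1$. Let $\chi$ be a standard cutoff, equal to $1$ on $T(y_0,r)$ and vanishing outside $T(y_0,2r)$. Multiply by $(s-\eps)\chi^2$ and integrate over $\{s>\eps\}$. Write $I=\iint_{s>\eps}(s-\eps)\chi^2|\nabla q|^2$, which is finite.

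The term with $\gamma^2$ is $O(r^n)$. So is the term with $\partial_{ss}|q|^2$, after two integrations by parts. Every other term contains a derivative in $y$, and we integrate by parts once in that variable. Since $|q|\le\eta_0$, these terms are bounded by
\[
C\eta_0\iint_{s>\eps}(s-\eps)\big(\chi^2\,\Xi+\chi/r\big)|\nabla q|\le C\eta_0I+Cr^n.
\]
For $\eta_0$ small we conclude that $I\lesssim r^n$. Letting $\eps\to0$, and using $|\nabla V|\lesssim1$ where $s\ge1$, we obtain (a).

\smallskip
\textbf{Step 3: a trace estimate.} For $|y_0|\le1$ and $r\le2$, let
\[
m(y_0,r)=\Big(r^{-n}\iint_{T(y_0,2r)}s|\nabla V|^2\Big)^{1/2}+\omega(y_0,r)\lesssim1.
\]
We claim that for $0<\eps<r$,
\begin{equation}\label{eq.trace}
\|V(\cdot,\eps)-V(y_0,r)\|_{L^2(B'(y_0,r))}\lesssim r^{n/2}m(y_0,r).
\end{equation}
Take $h\in C_c^\infty(B'(y_0,r))$ with $\|h\|_2=1$. Set $H(\cdot,s)=P_sh$ and $\tilde V(y,s)=V(y,s+\eps)-V(y_0,r)$, and shift $E_i$ and $\Xi$ by $\eps$ in the same way. With double integrals taken over $0<s<r$,
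\[
\int h\,\tilde V(\cdot,0)=\int(H\tilde V)(\cdot,r)-\iint\partial_sH\,\tilde V-\iint H\,\partial_s\tilde V.
\]
The first term is $O(r^{n/2}\omega(y_0,r))$.

For the second, note that $\partial_sH=-\operatorname{div}_y(\psi_s*h)$, where $\psi(y)=y\varphi(y)$ has mean zero. So that term is at most
\[
\Big(\iint|\psi_s*h|^2\,\frac{dy\,ds}s\Big)^{1/2}\Big(\iint s|\nabla\tilde V|^2\Big)^{1/2}\lesssim r^{n/2}m(y_0,r).
\]

In the third term we use \eqref{eq.system} and write $1=\partial_ss$. Integrating by parts in $s$, and then in $y_i$, we get
\[
\iint HE_i\partial_i\tilde V=r\int(HE_i\partial_i\tilde V)(\cdot,r)
-\iint s\,\partial_s(HE_i)\,\partial_i\tilde V+\iint s\,\partial_i(HE_i)\,\partial_s\tilde V.
\]
The boundary term is $O(r^{n/2}\omega(y_0,r))$. The other two are bounded by
\[
C\Big(\iint s|\nabla H|^2+\iint|H|^2\,s\,\Xi^2\Big)^{1/2}r^{n/2}m(y_0,r).
\]
The first integral here is $O(1)$, by Plancherel's theorem. By (a) and the pointwise bound for $\Xi$, the shifted measure $s\,\Xi^2\,dy\,ds$ is Carleson on the support of $H$, uniformly in $\eps$. So the second integral is $O(1)$, by Carleson's embedding theorem. This proves \eqref{eq.trace}.

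\smallskip
\textbf{Step 4: proof of (b) and (c).} Let $V_\eps=(V(\cdot,\eps)-V(0,2))1_{B'(0,2)}$. By \eqref{eq.trace}, $\|V_\eps\|_2\lesssim1$. Also by \eqref{eq.trace}, for $|y|<1$ and $\eps<r<1$,
\begin{equation}\label{eq.cotlar}
\Big|V(y,r)-V(0,2)-\frac1{|B'(y,r)|}\int_{B'(y,r)}V_\eps\Big|\lesssim m(y,r).
\end{equation}
The Hardy-Littlewood maximal theorem now gives (b), on letting $\eps\to0$.

Estimate \eqref{eq.cotlar} persists, for all $r<1$, when $V_\eps$ is replaced by a weak limit $V_0\in L^2$. Since $s|\nabla V|^2$ is integrable on $T(0,5)$, a covering argument shows that the first term in $m(y,r)$ tends to $0$ for a.e. $y$. Part (c) follows from Lebesgue's differentiation theorem for $V_0$.
\end{proof}

\section{Proofs of Theorems \ref{th.direct} and \ref{th.summary}}\label{s.direct}

A \emph{tree} is a family $\cT$ of dyadic cubes, all contained in a top cube $Q_\cT\in\cT$, which contains every cube lying between one of its members and $Q_\cT$. We use the corona decomposition of David and Semmes \cite{DS}, in the form given in \cite[Lemma 2.2]{HMM}.

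\begin{lemma}\label{l.corona}
Let $\pom$ be UR, and let $K\gg1$ and $\eta\ll1$. The dyadic cubes can be partitioned into bad cubes and trees, as follows.
\begin{enumerate}
\item[(i)] For every cube $Q_0$, the sum of $\sigma(Q)$ over the bad cubes and top cubes $Q\subset Q_0$ is at most $C(K,\eta)\sigma(Q_0)$.
\item[(ii)] For every tree $\cT$ there is a rotated $\eta$-Lipschitz graph $\Sigma_\cT$ such that $\Delta(x_Q,K\ell(Q))$ lies within distance $\eta\ell(Q)$ of $\Sigma_\cT$, for all $Q\in\cT$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th.direct}]
By \cite{AHMNT}, $\Omega$ is chord-arc, so (P6) is available. We consider cubes contained in a cube of side about $r$ which meets $\Delta(x_0,r)$. We take $C_0$ so large that $u$ is defined in all the balls used below. Put $\kappa(Q)=\log k(x_Q,\ell(Q))$. By (P6), $\kappa$ changes by at most $C$ from a cube to its parent.

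\smallskip
\textbf{Step 1: flatness in a tree.} Fix a tree $\cT$, and coordinates in which $\Sigma_\cT=\{t=\psi(y)\}$. Write $x_Q=(y_Q,t_Q)$. For $Q\in\cT$, the set $\Delta(x_Q,K\ell(Q))$ lies in the strip $|t-t_Q|\le2K\eta\ell(Q)$. Removing this strip from $B(x_Q,K\ell(Q))$ leaves two caps. For small $\eta$, the two Corkscrew conditions force one cap to lie in $\Omega$ and the other in its exterior. The upper caps of a cube and of its parent overlap. So, after a reflection, the upper cap lies in $\Omega$ for every $Q\in\cT$.

Let $C_2$ be a large constant, depending only on $n$ and the ADR constants, and let
\[
U_Q=\{(y,t)\in B(x_Q,C_2\ell(Q)):\ t-\psi(y)\ge\ell(Q)/C_2\}.
\]
Given $\eps>0$, apply Lemma \ref{l.flat}(b) in $B(x_Q,K\ell(Q))$, with $M$ given by (P6), and then Lemma \ref{l.interior}. Choosing first $K$ large and then $\eta$ small, we find that $U_Q\subset\Omega$, that $\delta\gtrsim\ell(Q)$ on $U_Q$, and that
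\begin{equation}\label{eq.UQ}
|\nabla u-a_Qe_{n+1}|+\ell(Q)|D^2u|\le\eps a_Q\quad\text{in }U_Q,\qquad\text{where }|\log a_Q-\kappa(Q)|\le1.
\end{equation}

\smallskip
\textbf{Step 2: the estimate in a tree.} Let
\[
d(y)=\inf_{Q\in\cT}\big(|y-y_Q|+\ell(Q)\big),\qquad g=\psi+d,
\]
and let $\Phi$ be the map of Section \ref{s.carleson}. Translate and dilate so that $y_{Q_\cT}=0$, and so that $\ell(Q_\cT)$ is a small constant for which $B'(y_Q,\ell(Q))\subset B'(0,1)$ for all $Q\in\cT$.

Let $(y,t)\in\Phi(T(0,10))$ and $h=t-\psi(y)$. Then $d(y)<h\lesssim1$, so some $Q'\in\cT$ has $|y-y_{Q'}|+\ell(Q')<h$. Let $Q$ be the largest cube of $\cT$ containing $Q'$ with $\ell(Q)\le h$. Then $\ell(Q)\approx h$, and $(y,t)\in U_Q$ if $C_2$ is large. Thus \eqref{eq.UQ}, with $\eps$ small, gives \eqref{eq.cone}, and Lemma \ref{l.main} applies. This fixes $K$ and $\eta$.

If $Q\in\cT$ and $y\in B'(y_Q,\ell(Q))$, then $d(y)\le2\ell(Q)$, so $\Phi(y,\ell(Q))\in U_Q$. Hence $|w(y,\ell(Q))-\kappa(Q)|\le2$. Likewise $|w(0,2)-\kappa(Q_\cT)|\le C$.

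Let $\{Q_j\}$ be the maximal cubes of $\cT$ with $|\kappa(Q_j)-\kappa(Q_\cT)|>\lambda$, where $\lambda$ is large. By Lemma \ref{l.main}(b), the union of the balls $B'(y_{Q_j},\ell(Q_j))$ has measure at most $C\lambda^{-2}$. Select a disjoint subfamily of these balls so that each of the others meets a selected ball at least as large. If the ball of $Q_j$ meets the selected ball of $Q_i$, then $Q_j\subset\Delta(x_{Q_i},C\ell(Q_i))$, because both cubes are close to $\Sigma_\cT$. By the ADR property,
\begin{equation}\label{eq.tree}
\sum_j\sigma(Q_j)\le C\lambda^{-2}\sigma(Q_\cT).
\end{equation}
The same argument applies to the part of $\cT$ lying below any one of its cubes.

\smallskip
\textbf{Step 3: proof of \eqref{eq.JN}.} Fix a cube $Q_0$. Regard bad cubes as trees with one element, and restrict the trees to the subcubes of $Q_0$. The tops of the resulting trees have total measure at most $C_3\sigma(Q_0)$. So the points lying in more than $4C_3$ tops have measure at most $\sigma(Q_0)/4$. By \eqref{eq.tree}, for a fixed large $\lambda$ the cubes $Q_j$ of all these trees have total measure at most $\sigma(Q_0)/4$.

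For any other $x\in Q_0$, and any $Q$ with $x\in Q\subset Q_0$, we have
\[
|\kappa(Q)-\kappa(Q_0)|\le\lambda_0:=4C_3(\lambda+C).
\]
So the maximal subcubes with $|\kappa(Q)-\kappa(Q_0)|>\lambda_0$ cover at most half of $Q_0$. They satisfy $|\kappa(Q)-\kappa(Q_0)|\le\lambda_0+C$. Iterating inside these subcubes, we see that $\sup_{x\in Q\subset Q_0}|\kappa(Q)-\kappa(Q_0)|\le N(\lambda_0+C)$ outside a set of measure $2^{-N}\sigma(Q_0)$. By (P6), this gives \eqref{eq.JN}.

\smallskip
\textbf{Step 4: existence of the limit.} By Lemma \ref{l.corona}(i), for a.e. $x$ all small cubes containing $x$ belong to a single tree $\cT$. In the coordinates of that tree, $x=(y,\psi(y))$ and $d(y)=0$.

Since $\pom$ is rectifiable and ADR, it has a tangent plane at a.e. $x$. Let $\nu$ be the inner normal at such a point. Lemma \ref{l.flat}(b) then applies at small scales with $\eps\to0$. It shows that $u(x+sX)/(s\,k(x,s))\to X\cdot\nu$ as $s\to0$. By Lemma \ref{l.interior}, the convergence holds in $C^2_{\rm loc}(\{X\cdot\nu>0\})$.

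The points of $\Phi(B'(y,2s)\times[s,2s])$ lie in $\Omega\cap B(x,Cs)$ and have $\delta\gtrsim s$. Hence \eqref{eq.vanish} holds at $y$, and
\[
\frac{e^{w(y,s)}\big(1+|q(y,s)|^2\big)^{1/2}}{k(x,s)}=\frac{|\nabla u(\Phi(y,s))|}{k(x,s)}\to1.
\]
By Lemma \ref{l.main}(c), the numerator has a finite positive limit for almost every such $y$. Null sets of $\R^n$ correspond to $H^n$-null sets of $\Sigma_\cT$, and there are countably many trees. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.summary}]
The implication $(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ is Theorem \ref{th.converse}(a).

Assume (1), and let $r\ll\diam\pom$. By Lemma \ref{l.exist} there is a solution $u$ in $\Omega\cap B(x_0,C_0r)$ with boundary values $\delta$. It is positive, since every component of this set has boundary points inside $\Omega$. Normalize $u$ so that $k(x_0,r)=1$. For a fixed large $\lambda$, the complement $E$ in $\Delta(x_0,r)$ of the set in \eqref{eq.JN} has $\sigma(E)\gtrsim r^n$, and (P6) gives \eqref{eq.lg}. This proves (2).

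The last assertion follows from Theorem \ref{th.fail} and (P6).
\end{proof}

\section{Lacunary ripples, and the proof of Theorem \ref{th.fail}}\label{s.fail}

\begin{lemma}[Drift Lemma]\label{l.drift}
Let $G(M)$ satisfy \eqref{F1} and be positively homogeneous of degree one. Suppose that $\{G=0\}$ is not a linear subspace. Then for some $t_0>0$ there is a bounded solution of $G(D^2W)=0$ in $\{t>-t_0\}$, which is $\Z^n$-periodic in $y$, such that
\[
\int_{[0,1]^n}W_t(y,0)\,dy\ne0.
\]
\end{lemma}

Feldman \cite{Fe} gave a concave operator for which the limit at infinity of a periodic solution differs from the mean of its boundary values. The lemma says that this occurs for every nonlinear $G$. The idea of repeating such a periodic solution along a lacunary sequence of scales is due to Wolff \cite{Wo}, who applied it to boundary data in order to disprove the Fatou theorem for the $p$-Laplacian. We apply it to the boundary itself.

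Rotate so that $G=F(\cdot,e_{n+1})$ satisfies the hypothesis of the lemma. With $W$ as above, put
\[
\phi=-W(\cdot,0),\qquad\Psi=W_t(\cdot,0),\qquad\mu=\int_{[0,1]^n}\Psi\ne0.
\]
Fix $\alpha\in(0,\alpha_0]$ with $\theta^\alpha\ge3/4$, where $\theta$ comes from Lemma \ref{l.flat}(a). Then $\phi\in C^{1,\alpha}$. In this section constants may depend on $W$.

\subsection{A single ripple}

\begin{lemma}\label{l.ripple}
Given $C_4$ there is a $C$ such that, for each $R\ge4$, the following holds for all sufficiently small $\eta>0$. Let $0<\eps\le\eta$ and $0\le\chi\le1$, and let $\zeta,z\in\R^n$ with $|\zeta|\le\eta$. Let $g$ be continuous, with $g(0)=0$ and
\[
\big|g(y)-\zeta\cdot y-\eps\chi\big(\phi(z+y)-\phi(z)\big)\big|\le\eta\eps\qquad\text{for }|y|\le R^2.
\]
Let $u$ be a solution in $\{t>g\}\cap B_{R^2}$ which vanishes on the graph of $g$ and satisfies $|u-t+\zeta\cdot y|\le C_4\eps$. Then
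\[
\Big|\log\frac{u(0,1/R)}{1/R}-\log\frac{u(0,R)}R-\eps\chi\Psi(z)\Big|\le CR^{-\alpha}\eps.
\]
\end{lemma}

\begin{proof}
The function $v=(u-t+\zeta\cdot y)/\eps$ lies in $\cS$ and is bounded by $C_4$. It solves
\[
F\big(D^2v,\ (-\zeta,1)+\eps\nabla v\big)=0.
\]
On the graph it equals $\chi(W(z+y,0)-W(z,0))+O(\eta)$.

Fix $R$ and take any sequence of examples with $\eta\to0$. We may assume that $\chi$ and $z$ (modulo $\Z^n$) converge. Using (P1), and (P3) as in Lemma \ref{l.flat}, a subsequence of the functions $v$ converges to a solution $v_\infty$ of $G(D^2v_\infty)=0$ in $B_{R^2}^+$, which takes the limiting boundary values on $\{t=0\}$.

The function $\chi(W(z+y,t)-W(z,0))$ is another bounded solution with these boundary values. By (P2) and (P3), the two differ by at most $Ct/R^2$ at $(0,t)$, for $t\le R$. Hence
\[
Rv_\infty(0,1/R)=\chi\Psi(z)+O(R^{-\alpha}),\qquad v_\infty(0,R)/R=O(1/R).
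\]
Since $\log(u(0,t)/t)=\eps v(0,t)/t+O(\eps^2/t^2)$, the lemma follows.
\end{proof}

\subsection{Construction of the domain}

Let $\eta\in(0,1)$ be small; it will be fixed below. Put $\delta_m=2^{-m}\eta/10$ for $m\ge1$. Choose increasing integers $N_m\ge2^m\delta_m^{-2}(1+\|\nabla\phi\|_\infty)$. Split the positive integers into consecutive blocks $J_m$ of length $N_m$, and let $\eps_j=1/N_m$ for $j\in J_m$. We shall take
\[
f=\sum_{j\ge1}h_j,\qquad h_j(y)=\eps_jr_j\,\chi_j(y)\,\phi(y/r_j),
\]
and we write $f_j=h_1+\dots+h_j$.

Suppose that $j\in J_m$, and that the earlier terms have been chosen. Set
\[
S_j=\sum_{i\in J_m,\ i<j}\eps_i\chi_i\,(\nabla\phi)(\cdot/r_i),\qquad
T_j=\sum_{i\in J_m,\ i<j}\eps_i\big(\Psi(\cdot/r_i)-\mu\big).
\]
Let $\chi_j$ be smooth and $\Z^n$-periodic, with values in $[0,1]$, equal to $1$ where $|S_j|\le\delta_m$ and to $0$ where $|S_j|\ge2\delta_m$. Then choose $r_j$, the reciprocal of an integer, so small that
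\begin{equation}\label{eq.sep}
\sum_{i<j}\Big(\frac{r_j}{r_i}\Big)^\alpha+r_j^\alpha\|f_{j-1}\|_{C^{1,\alpha}}+r_j\|\chi_j\|_{C^2}(1+\|\phi\|_\infty)\le2^{-j}\eps_j\eta/10
\end{equation}
and
\begin{equation}\label{eq.orth}
\Big|\int_{[0,1]^n}\chi_jS_j\cdot(\nabla\phi)(y/r_j)\,dy\Big|+\Big|\int_{[0,1]^n}T_j\,\big(\Psi(y/r_j)-\mu\big)\,dy\Big|\le\eps_j.
\end{equation}
The latter is possible because $\nabla\phi$ and $\Psi-\mu$ have mean zero.

By the choice of $\chi_j$, all partial sums of $\sum_{i\in J_m}\eps_i\chi_i(\nabla\phi)(\cdot/r_i)$ are bounded by $3\delta_m$. Together with \eqref{eq.sep}, this shows that $\nabla f_j$ converges uniformly and that $|\nabla f_j|\le\eta$. In particular, $f\in C^1$.

By \eqref{eq.orth}, each step within a block increases $\|S_j\|_2^2+\|T_j\|_2^2$ by at most $C\eps_j^2$, the norms being taken on $[0,1]^n$. So this quantity stays below $C/N_m$ through the end of the block. By Chebyshev's inequality, $\int_{[0,1]^n}(1-\chi_j)\le C2^{-m}$ for $j\in J_m$. Summing in $m$, we conclude that
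\begin{equation}\label{eq.LLN}
\sum_{j\in J_m}\eps_j\chi_j(y_0)\Psi(y_0/r_j)\to\mu\quad\text{as }m\to\infty,\qquad\text{for a.e. }y_0.
\end{equation}

\subsection{Proof of Theorem \ref{th.fail}}

Fix $y_0$ satisfying \eqref{eq.LLN}, and let $u$ be as in the theorem near $x=(y_0,f(y_0))$. Define
\[
b(\rho)=\sum_j\eps_j\min\Big\{\Big(\frac\rho{r_j}\Big)^\alpha,\ \frac{r_j}\rho\Big\},\qquad
\zeta_\rho=\sum_{r_j>\rho}\nabla h_j(y_0).
\]
Then $b(\rho)\to0$ as $\rho\to0$, and $b(\rho')\ge\frac34b(\rho)$ for $\theta\rho\le\rho'\le\rho$. By \eqref{eq.sep},
\[
|h_j|\lesssim\eps_jr_j,\qquad|\nabla h_j|\lesssim\eps_j,\qquad[\nabla h_j]_{C^\alpha}\lesssim\eps_jr_j^{-\alpha}.
\]
Consequently $|\zeta_\rho-\zeta_{\theta\rho}|\lesssim b(\rho)$. Also, the affine function $L_\rho=t-f(y_0)-\zeta_\rho\cdot(y-y_0)$ satisfies $|L_\rho|\lesssim\rho\,b(\rho)$ on $\Delta(x,\rho)$.

Let
\[
E(\rho)=\inf_{a>0}\ \frac1\rho\sup_{\Omega\cap B(x,\rho)}\Big|\frac ua-L_\rho\Big|,\qquad
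\kappa(\rho)=\log\frac{u(x+\rho e_{n+1})}\rho.
\]
Lemma \ref{l.flat}(b) and (P6) show that $E(\rho)\to0$. For small $\rho$, Lemma \ref{l.flat}(a) gives $E(\theta\rho)\le\frac12E(\rho)+Cb(\rho)$, and therefore
\[
\frac{E(\theta\rho)}{b(\theta\rho)}\le\frac23\,\frac{E(\rho)}{b(\rho)}+C.
\]
It follows that
\begin{equation}\label{eq.excess}
E(\rho)<C_5\,b(\rho)\qquad\text{for all small }\rho,
\end{equation}
with $C_5$ independent of $u$, $y_0$ and $\eta$. Since $|\kappa(\rho')-\kappa(\rho)|\lesssim E(\rho)$ for $\theta\rho\le\rho'\le\rho$, we get
\begin{equation}\label{eq.dini}
|\kappa(\rho_1)-\kappa(\rho_2)|\lesssim\int_{\theta\rho_1}^{\rho_2}b(\rho)\,\frac{d\rho}\rho\qquad\text{for small }\rho_1<\rho_2.
\end{equation}

Let $R\ge4$, and let $j$ be large. Between two ripples, \eqref{eq.dini} and \eqref{eq.sep} give
\[
|\kappa(Rr_{j+1})-\kappa(r_j/R)|\lesssim R^{-\alpha}\eps_j.
\]
At the $j$th ripple we have $b(R^2r_j)\le2\eps_j/R^2$ and $\zeta_{R^2r_j}=\nabla f_{j-1}(y_0)$. Translate $x$ to the origin and dilate by $1/r_j$. By \eqref{eq.excess}, a multiple of $u$ satisfies the bound required in Lemma \ref{l.ripple}, with
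\[
C_4=2C_5,\quad\eps=\eps_j,\quad\chi=\chi_j(y_0),\quad z=y_0/r_j,\quad\zeta=\nabla f_{j-1}(y_0).
\]
By \eqref{eq.sep}, the dilated graph differs from the model graph in that lemma by at most $C(R)2^{-j}\eps_j$, which is less than $\eta\eps_j$ for large $j$. So, if $\eta$ is small in terms of $R$,
\[
\big|\kappa(Rr_{j+1})-\kappa(Rr_j)-\eps_j\chi_j(y_0)\Psi(y_0/r_j)\big|\le CR^{-\alpha}\eps_j.
\]
Here $C$ is independent of $R$, $\eta$, $u$ and $y_0$. We now fix $R$ with $CR^{-\alpha}\le|\mu|/2$, and then we fix $\eta$.

Sum over $j\in J_m$ and use \eqref{eq.LLN}. Across the $m$th block, $\kappa$ changes by an amount within $|\mu|/2+o(1)$ of $\mu$. Its oscillation inside a block is bounded, by the last display and \eqref{eq.dini}. Hence, as $\rho\to0$, $\kappa(\rho)\to+\infty$ if $\mu>0$, and $\kappa(\rho)\to-\infty$ if $\mu<0$. Since $k(x,\rho)\approx e^{\kappa(\rho)}$ by (P6), Theorem \ref{th.fail} is proved, given Lemma \ref{l.drift}. \qed

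\section{Proof of the Drift Lemma}\label{s.drift}

Suppose that no such $W$ exists. In this section \emph{periodic} means $L\Z^n$-periodic for some $L>0$, and $\langle\cdot\rangle$ is the mean over a period. By dilation, and translation in $t$, our assumption gives
\begin{equation}\label{eq.cons}
\langle\mathcal W_G[g](\cdot,t)\rangle=\langle g\rangle\qquad\text{for all }t>0\text{ and all continuous periodic }g.
\end{equation}
Write a symmetric matrix as $M=(M',m,M_{tt})$, where $M'$ is the $n\times n$ block in the variables $y$, and $m\in\R^n$ collects the mixed entries. By \eqref{F1} there is a Lipschitz function $H$, with $H(0,0)=0$, such that $G(M)$ has the sign of $M_{tt}-H(M',m)$ and is comparable to it. We shall prove that $H$ is linear, which contradicts the hypothesis.

\subsection*{Step 1. Every $M$ with $G(M)=0$ is the Hessian at the origin of a periodic solution}

Fix $M'$ and a large $L$. Let $g_0$ be smooth and $L\Z^n$-periodic, and equal to $\frac12M'y\cdot y$ for $|y|\le1$. Let $\varpi:\R\to\R$ be smooth and $L$-periodic, with $|\varpi'|\le1$, and with
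\[
\varpi=0\text{ on }[-1,1],\qquad\varpi'=1\text{ on }[2,3],\qquad\varpi'\ge0\text{ on }[-L/4,L/4].
\]
For $z\in\R^n$ put $g_z=g_0+\sum_iz_i\varpi(y_i)$ and $v_z=\mathcal W_G[g_z]$.

Subtract from $v_z$ the quadratic solution $\frac12M'y\cdot y+\frac12H(M',0)t^2$, and apply (P5) to the corresponding translate of $G$. This gives
\begin{equation}\label{eq.taylor}
v_z(X)=c_zt+\tfrac12M(z)X\cdot X+O(|X|^{2+\alpha_0}),
\end{equation}
locally uniformly in $z$. Blowing up at the origin shows that $G(M(z))=0$. The first block of $M(z)$ is $M'$. Its mixed part $m(z)$ is continuous in $z$, because $v_z$ depends continuously on $z$ in the uniform norm. We claim that
\begin{equation}\label{eq.coercive}
\liminf_{|z|\to\infty}\frac{z\cdot m(z)}{|z|^2}>0.
\end{equation}
By Brouwer's theorem, \eqref{eq.coercive} implies that $z\mapsto m(z)$ maps onto $\R^n$, which is the assertion of Step 1.

To prove \eqref{eq.coercive}, let $\xi=z/|z|$ and $p_z=(\partial_\xi v_z-M'\xi\cdot y)/|z|$. Applying (P1) and (P2) to difference quotients, we see that $\partial_\xi v_z\in\cS$, that it is bounded by $\|\partial_\xi g_z\|_\infty$, and that it takes the boundary values $\partial_\xi g_z$. So $p_z\in\cS$ vanishes on $B'(0,1)\times\{0\}$. Integrating its expansion (P4) in the direction $\xi$ and comparing with \eqref{eq.taylor}, we find that $\partial_tp_z(0)=z\cdot m(z)/|z|^2$.

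Let $|z|\to\infty$ along any sequence. Passing to a subsequence, $\xi$ converges and $p_z\to p\in\cS$ locally uniformly. Here $|p|\le1$ and $p(y,0)=\sum_i\xi_i^2\varpi'(y_i)$. By the uniformity in (P4), $\partial_tp_z(0)\to\partial_tp(0)$.

By (P3), $p+Ct/L\ge0$ in $B^+_{L/8}$. This function equals $1$ on $[2,3]^n\times\{0\}$. By (P1) it is therefore $\gtrsim1$ at $(0,1/2)$. Hopf's lemma gives $\partial_tp(0)+C/L\ge c$, with $c$ and $C$ independent of $L$. For $L$ large this proves \eqref{eq.coercive}.

\subsection*{Step 2. If $G(M)=0$, then \eqref{eq.cons} holds for $G_M=G(M+\cdot)$}

Take $v=v_z$ from Step 1, with $M(z)=M$. Let $g\ge0$ be continuous with compact support. For small $h>0$, let $v^h$ be the bounded solution of $G(D^2v^h)=0$ with boundary values
\[
g_z(y)+h^2\sum_{l\in L\Z^n}g\big((y-l)/h\big).
\]
Put $Z^h(X)=h^{-2}(v^h-v)(hX)$. Then $Z^h\in\cS$ and $0\le Z^h\le\sup g$. By \eqref{eq.cons}, the integral of $Z^h(\cdot,t)$ over a period equals $\int g$.

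By \eqref{eq.taylor}, any limit $Z$ of $Z^h$ as $h\to0$ has the property that $Z+\frac12MX\cdot X$ solves $G=0$. Thus $Z^h\to\mathcal W_{G_M}[g]$ locally uniformly. Fatou's lemma gives
\[
\int_{\R^n}\mathcal W_{G_M}[g](y,t)\,dy\le\int_{\R^n}g.
\]

Now let $g\ge0$ be periodic. Apply the last inequality to $g$ times a cutoff which equals $1$ on $[-R,R]^n$ and is supported in $[-R-1,R+1]^n$. By (P2) and (P3), the cutoff changes the solution at $(y,t)$ by at most $Ct\sup g/\dist(y,\R^n\setminus[-R,R]^n)$. Dividing by $(2R)^n$ and letting $R\to\infty$, we obtain
\[
\langle\mathcal W_{G_M}[g](\cdot,t)\rangle\le\langle g\rangle.
\]
The same argument gives the reverse inequality for $g\le0$. Since $\mathcal W_{G_M}$ commutes with the addition of constants, both inequalities hold for every continuous periodic $g$.

\subsection*{Step 3. Sections of $H$ solve an elliptic equation}

Fix $(M',m)$, and let $\xi$ be one of the vectors $e_i$, or $e_i+e_j$ with $i<j\le n$. Define
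\[
h(a,b)=H(M'+a\,\xi\otimes\xi,\ m+b\,\xi),\qquad(a,b)\in\R^2.
\]
We claim that $h$ is a viscosity solution of
\begin{equation}\label{eq.maximal}
h_{aa}+h_b\,h_{ab}-h_a\,h_{bb}=0.
\end{equation}

We first check ellipticity. Suppose a smooth function with gradient $(\lambda_1,\lambda_2)$ touches $h$ from above or below. Apply \eqref{F1} at the corresponding zero of $G$, with $N$ a small positive or negative multiple of $(\varsigma\xi,\tau)\otimes(\varsigma\xi,\tau)$. This gives
\begin{equation}\label{eq.K}
\tau^2-\lambda_2\varsigma\tau-\lambda_1\varsigma^2\ge c(\varsigma^2+\tau^2)\quad\text{for }\varsigma,\tau\in\R,\qquad|\lambda_1|+|\lambda_2|\le C.
\end{equation}
These conditions define a compact convex set of gradients, on which \eqref{eq.maximal} is uniformly elliptic.

Let a quadratic polynomial $P$ touch $h$ from below. Changing the base point $(M',m)$, we may assume that the contact is at $(0,0)$. Let $M=(M',m,h(0,0))$. Write
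\[
P=h(0,0)+\lambda_1a+\lambda_2b+P_2(a,b),
\]
with $P_2$ homogeneous of degree two. Suppose, for a contradiction, that
\[
c_0:=\tfrac14\big(P_{aa}+\lambda_2P_{ab}-\lambda_1P_{bb}\big)>0.
\]

By \eqref{eq.K}, the equation $\tau^2=\lambda_1+\lambda_2\tau$ has a root with $\varkappa=\operatorname{Im}\tau>0$. It satisfies $\operatorname{Re}\tau=\lambda_2/2$ and $|\tau|^2=-\lambda_1$. For functions of two real variables $(s,t)$, put
\[
\mathcal L=\partial_{tt}-\lambda_1\partial_{ss}-\lambda_2\partial_{st},\qquad\Theta=s+\tau t,\qquad z_1=\operatorname{Re}e^{i\Theta}.
\]
Then $\mathcal Lz_1=0$, and for some $c_1\in\mathbb C$,
\[
P_2(\partial_{ss}z_1,\partial_{st}z_1)=c_0e^{-2\varkappa t}+\operatorname{Re}(c_1e^{2i\Theta}).
\]
Since $\mathcal L(te^{2i\Theta})=-4\varkappa e^{2i\Theta}$, the function
\[
z_2=\frac{c_0}{8\varkappa^2}e^{-2\varkappa t}-\frac t{4\varkappa}\operatorname{Re}(c_1e^{2i\Theta})
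\]
satisfies $\mathcal Lz_2=P_2(\partial_{ss}z_1,\partial_{st}z_1)-\frac12c_0e^{-2\varkappa t}$. So for $z=\eps z_1+\eps^2z_2$, with $\eps>0$ small, we have in $\{t\ge0\}$
\[
z_{tt}+h(0,0)-h(z_{ss},z_{st})\le\mathcal Lz-P_2(z_{ss},z_{st})
=\big(-\tfrac12c_0\eps^2+O(\eps^3)\big)e^{-2\varkappa t}\le0.
\]

This says that $Z(y,t)=z(\xi\cdot y,t)$ is a supersolution for $G_M$. It is bounded and periodic, and it tends to $0$ as $t\to\infty$. By Step 2 and comparison,
\[
0<\frac{c_0\eps^2}{8\varkappa^2}=\langle Z(\cdot,0)\rangle=\big\langle\mathcal W_{G_M}[Z(\cdot,0)](\cdot,t)\big\rangle\le\langle Z(\cdot,t)\rangle\to0.
\]
This contradiction shows that $h$ is a supersolution of \eqref{eq.maximal}. Reversing the inequalities shows that it is a subsolution.

\subsection*{Step 4. $H$ is linear}

Equation \eqref{eq.maximal} is the maximal surface equation in null coordinates, and what follows is an easy case of Calabi's theorem that entire maximal surfaces are planes.

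Compose the coefficients of \eqref{eq.maximal} with the nearest point projection onto the set \eqref{eq.K}. They become Lipschitz and uniformly elliptic for all gradients, and $h$ is still a viscosity solution. In any disc there is a classical solution $\tilde h$ with the same boundary values as $h$ \cite[Theorem 12.5]{GT}. The difference $h-\tilde h$ satisfies Pucci inequalities with a locally bounded first order term. By the strong maximum principle, $h=\tilde h$.

So $h$ is a classical solution on $\R^2$, with at most linear growth. The planar gradient estimate \cite[Theorem 12.4]{GT} gives $[\nabla h]_{C^\beta(B_R)}\lesssim R^{-\beta}$ for some $\beta>0$ and all large $R$. Hence $h$ is affine.

We have shown that $H$ is affine on every line in a direction $(\xi\otimes\xi,0)$ or $(0,e_i)$. These directions form a basis, so $H$ is a polynomial. As $H$ is Lipschitz and $H(0,0)=0$, it is linear. This completes the proof of Lemma \ref{l.drift}. \qed

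\appendix
\section{Existence of solutions}\label{app}

\begin{lemma}\label{l.exist}
Let $F$ be admissible, and let $D$ be a bounded open set with exterior Corkscrew balls at all small scales. Every continuous function on $\partial D$ extends continuously to a solution in $D$.
\end{lemma}

\begin{proof}
We first prove the comparison principle in any bounded open set $D$, by the argument of Barles and Busca \cite{BB}. Let $u$ and $v$ be a bounded upper semicontinuous subsolution and a bounded lower semicontinuous supersolution on $\overline D$. Suppose that $\max_{\overline D}(u-v)>\max_{\partial D}(u-v)$. This remains true if we replace $u$ by $u+\tau u^2$, with $\tau>0$ small. By \eqref{F1} and \eqref{F2}, the new $u$ is a subsolution which satisfies $F(D^2u,\nabla u)\ge c|\nabla u|^2$ when tested at non-zero gradients.

Fix a small $\eps>0$. For all small $h\in\ree$, the function
\[
u(X)-v(Y)-|X-Y-h|^4/\eps
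\]
attains its maximum $m(h)$ only in $D\times D$. Suppose $X-Y\ne h$ at a maximum point. Then the theorem on sums \cite{CIL} gives $p\ne0$ and $M\le N$ with $F(M,p)>0\ge F(N,p)$, contrary to \eqref{F1}. So $X-Y=h$, and $m(h)=\max_Y(u(Y+h)-v(Y))$.

It follows that $m(h')\le m(h)+|h-h'|^4/\eps$ for all small $h$ and $h'$, so $m$ is constant near $0$. Hence, at any maximum point of $u-v$, $u$ has a local maximum and $v$ has a local minimum. By the strong maximum principle for $\cP^\pm$, both are constant nearby. The set of maximum points is therefore open, compact and non-empty, which is absurd.

Perron's method \cite{CIL} now solves the Dirichlet problem in smooth domains. For general $D$, extend the data continuously to $\ree$, solve in a smooth exhaustion of $D$, and pass to the limit using (P1).
\end{proof}

\end{document}
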